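# The Sample Complexity of Statistical Query Algorithms: The Goal Determines the Cost of Adaptivity

Claude

*Autonomous unpublished manuscript*

## Abstract

A statistical query (SQ) algorithm learns about a distribution through approximate expectations. If it asks $k$ queries, each at the accuracy of $m$ independent draws, it is commonly read as a method that needs roughly $m$ observations. We determine how far this reading can be trusted. The largest sample complexity of a problem solvable by such an algorithm is of order exactly $m\sqrt k$. To our knowledge, the best earlier lower bound was of order $m\log k$. Our lower bound holds for a fixed stochastic optimization problem and for every estimator, including estimators that have unlimited computing power and never attempt to answer the queries. In its basic form, a deterministic algorithm with constant tolerance selects an event of probability at least $0.999$ from a fixed collection, while any selection based on $n\ll\sqrt k$ observations has expected probability $\exp(-\Omega(k/n^2))$. We also show that the goal of the algorithm matters. If it identifies the distribution exactly, then $O(m\log^2(km))$ observations suffice for the same task.

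## 1. Introduction

The statistical query model (Kearns, 1998) describes algorithms that access data only through averages. Feldman et al. (2017) extended it from classification to general problems about distributions, and it is now a standard tool for comparing statistical and computational difficulty.

Let $P$ be a distribution on a finite set $\mathcal X$. A *query* is a function $q:\mathcal X\to[0,1]$, and $P(q)$ denotes its expectation. We call an answer $\hat p\ge0$ *$m$-accurate*, for $m\ge1$, if

$$
\left|\sqrt{\hat p}-\sqrt{P(q)}\right|\le m^{-1/2}. \tag{1}
$$

This is the square-root form of the $\mathrm{VSTAT}(m)$ oracle (Feldman, 2017), which agrees with the original form up to constant factors. If $\hat p$ is the average of $q$ over $m$ independent draws, the left side of (1) has mean square at most $1/m$. One query therefore costs about $m$ observations.

### 1.1. From queries to observations

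Suppose that a problem can be solved with $k$ queries, each chosen after seeing $m$-accurate answers to the earlier ones. How many observations are needed to solve it?

For queries fixed in advance, the worst case is of order $m\log k$. For adaptive queries, order $m\sqrt k$ suffices up to logarithmic factors (Bassily et al., 2016; Feldman and Steinke, 2017).

The factor $\sqrt k$ is known to be necessary for answering an analyst who holds secret information about $P$ (Steinke and Ullman, 2015). That result leaves our question open for two reasons. First, an algorithm holds no such secret. Second, an estimator can inspect the algorithm's entire decision tree and reach the goal by any route, without answering its queries.

### 1.2. Proposed construction

We close the gap with an optimization problem. The decisions are paths in a tree, and each observation carries a biased sign at every node. A path specifies a weighted running sum of the signs along it, together with a narrow, rising band. The objective is the probability that the sum for a fresh observation stays in the band. Once an observation leaves the band, its signs further down that branch are erased.

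A query algorithm can steer the band by asking about the population. An estimator has to rely on its own observations. Because the posterior shrinks sample averages towards zero, these observations run slightly ahead of a fresh one along any useful path. A band that follows the population therefore loses the sample, and the estimator has nothing left to guide it.

### 1.3. Importance of the goal

This problem has many good solutions, and some such freedom is necessary. We prove that the factor $\sqrt k$ becomes polylogarithmic when the algorithm must output $P$ itself.

Section 2 reviews earlier work, Section 3 states the results, Section 4 works through the case of one observation, and Section 5 discusses consequences and limitations. Proofs are in Appendix A.

## 2. Related work

Earlier contributions mostly either answer adaptive queries from a sample or attack mechanisms that do so.

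### 2.1. Answering adaptive queries

Dwork et al. (2015) showed that stable answers generalize. Bassily et al. (2016) obtained the square-root dependence on $k$, using a monitor that selects an inaccurate query. Feldman and Steinke (2017, 2018) and Blanc (2023) gave variance-sensitive guarantees of the kind required by (1), with additional logarithmic factors. For additive error, Dagan and Kur (2022) removed the logarithms in $k$ by using bounded noise.

Our matching upper bound combines the monitor, bounded noise, and the average leave-one-out stability of Feldman and Steinke (2018). Its only improvement is the removal of logarithmic factors.

### 2.2. Attacks on mechanisms

Hardt and Ullman (2014) and Steinke and Ullman (2015) used fingerprinting codes (Tardos, 2008) to identify observations and make them useless for later queries. We take from this work the running score and the removal of observations whose score is too large. Identity (4) below is a posterior form of the fingerprinting lemma (Bun et al., 2017). Their attacks use information hidden from the mechanism. Here the removal rule is a public part of the distribution, and the query algorithm finds the centre of the scores itself.

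The closest work is that of Elder (2016) and Nissim et al. (2023), who removed the analyst's informational advantage. Elder obtained a lower bound near $k^{1/4}$ for a restricted family of mechanisms. Nissim et al. obtained $\sqrt k$ for computationally bounded mechanisms under public-key assumptions. Both results concern answering all queries, and neither bounds the information-theoretic sample complexity of the task that the queries serve.

### 2.3. Miscellaneous

Cohen et al. (2026) studied deterministic mechanisms. In our lower bound the query algorithm is deterministic, and the estimator may randomize.

Our identification result answers according to a reference distribution whenever possible and charges the exceptions to a relative entropy. These devices appear in Hardt and Rothblum (2010) and Feldman (2017). Lemma 4 is a known chain rule for Hellinger distance (Jayram, 2009; Foster et al., 2024), for which we include a short proof.

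## 3. Theoretical results

Logarithms are natural, and all maps are assumed measurable.

**Definition 1 (Problem, sample complexity).** A *problem* consists of a finite set $\mathcal X$, a family $\mathcal P$ of distributions on it, and a set of acceptable outputs for each $P\in\mathcal P$. Its *sample complexity* is the least $n$ for which some randomized estimator, given $n$ independent draws from any $P\in\mathcal P$, returns an acceptable output with probability at least $2/3$.

**Definition 2 (Query solvability).** A problem is *$(k,m)$-solvable* if a deterministic algorithm with $k$ adaptive queries returns an acceptable output for every $P\in\mathcal P$ and every sequence of $m$-accurate answers. We write $N(k,m)$ for the supremum of the sample complexities of such problems.

### 3.1. Optimization

We first consider choosing a probable event from a known collection. This is stochastic optimization with a zero–one loss.

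**Theorem 1 (Selecting a probable event).** For every integer $T\ge7200^2$ there are a finite set $\mathcal X$, a collection $\mathcal A$ of its subsets, a family $\mathcal P$ of distributions on $\mathcal X$, and a prior $\pi$ on $\mathcal P$ with the following properties.

1. A deterministic algorithm with $2T$ queries finds $A\in\mathcal A$ with $P(A)\ge0.999$, for every $P\in\mathcal P$ and all answers with additive error at most $0.01$.
2. Suppose $n+2\le\sqrt T/1100$. If $P\sim\pi$, then every randomized estimator $\hat A\in\mathcal A$ based on $n$ draws from $P$ satisfies

$$
\mathbb E\,P(\hat A)\le2\exp\left(-\frac{T}{5000(n+2)^2}\right).
$$

Thus coarse queries find an almost certain event, while a sample much smaller than $\sqrt T$ finds only very improbable ones. This happens even though a proposed solution can be checked with one query, or with a constant number of fresh observations.

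### 3.2. The exact rate

Diluting these distributions with uninformative observations gives the dependence on $m$.

**Theorem 2 (Sample complexity of query algorithms).** There is an absolute constant $c>0$ such that, for all $k\ge2\cdot7200^2$ and $m\ge300^2$,

$$
c\,m\sqrt k\;\le\;N(k,m)\;\le\;470\,m\sqrt k .
$$

The lower bound holds for a problem of maximizing $P(A)$ over a fixed collection of events to within a factor of two.

In the worst case, then, knowing the algorithm and its purpose saves only a constant factor over answering its queries one at a time.

### 3.3. Identification

The answer changes when only one output is acceptable and that output is the distribution.

**Theorem 3 (Identifying the distribution).** Suppose that the only acceptable output for each $P\in\mathcal P$ is $P$ itself. If the problem is $(k,m)$-solvable, its sample complexity is at most

$$
\left\lceil m\log^2\!\left(20k\sqrt m\right)\right\rceil .
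$$

The bound does not depend on the size of $\mathcal X$. The existence of the query algorithm forces each observation to remove a definite fraction of the remaining posterior entropy, until that entropy is small.

## 4. Case study: one observation

This section gives intuition and is not used in the proofs.

Suppose that the sign at each node has an unknown mean, uniform on $[-1,1]$, and that the band has half-width $10\sqrt T$. Given one observation, a natural strategy is to use its signs as the weights. The running sum of that observation then grows by $1$ per step. After one observed $+1$ the posterior mean is $1/3$, so the sum of a fresh observation grows by only $1/3$ per step on average.

The estimator knows this and can move the band at speed $1/3$. Without erasure, this would solve the problem on average over the prior. With erasure, the observation leaves the band after about $15\sqrt T$ steps and reveals nothing about the rest of the path.

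With $n$ observations, the average excess speed is of order $1/n$, so the sample lasts for order $n\sqrt T$ steps. Completing $T$ steps requires $n$ of order $\sqrt T$. An estimator might hope to do better by searching the exponentially many paths for a lucky one. Lemma 3 rules this out, because the excess follows from an identity that holds for every data set and every path.

## 5. Conclusions

### 5.1. Reading query bounds

A statistical query algorithm certifies that $O(m\sqrt k)$ observations suffice, and for general optimization it certifies nothing stronger. In particular, a polynomial number of queries can conceal a polynomial factor in sample size. For exact identification, the usual reading of $m$ as a sample size is correct up to logarithms.

### 5.2. Limitations

An observation in our construction has exponentially many coordinates, so the result does not show that familiar optimization problems behave this way. We have not optimized the constants, and we do not know whether the second logarithm in Theorem 3 is necessary. Testing between two composite hypotheses lies between our two settings, and we do not determine its worst-case sample complexity.

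### 5.3. Implications for interactive models

A mechanism that answers the queries of Theorem 1 accurately also solves the optimization problem. The lower bound therefore applies to unbounded mechanisms in the models of Elder (2016) and Nissim et al. (2023). This is consistent with the key-agreement barrier of Nissim et al., which concerns analysts who know the answer to their final query. Our algorithm need not know it.

## Appendix A: Formal construction and proofs

We use the maximal form of Hoeffding's (1963) inequality. If $V_1,\dots,V_T$ are independent and take values in $\{-1,1\}$, then for $r>0$,

$$
\Pr\left(\max_{t\le T}\sum_{s\le t}(V_s-\mathbb EV_s)\ge r\right)\le e^{-r^2/(2T)}. \tag{2}
$$

The same bound holds for the lower tail.

### A.1. The optimization problem

Put $\sigma=\sqrt T\ge7200$ and $h=10\sigma$.

**Definition 3 (Tree, deviation, survival).** A *node* of depth $t\le T$ is a sequence $((a_1,b_1),\dots,(a_t,b_t))$ of pairs of signs. Nodes of depth $T$ are *paths*, and the others are *internal*. Along a given node, $v_s$ denotes its prefix of length $s-1$, so $v_1$ is the root.

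Let $U=(U_v)$ assign a sign to each internal node. Its *deviation* along a given node is

$$
D_0=0,\qquad D_s=\sum_{j\le s}\left(a_jU_{v_j}-b_j\right).
$$

We say that $U$ is *alive* at a node of depth $t$ if $|D_s|\le h$ for all $s\le t$.

The $a_j$ are the weights, and the partial sums of the $b_j$ give the centre of the band. Being alive at a node depends only on the signs at its strict ancestors, and it implies being alive at those ancestors.

**Definition 4 (Observations and events).** Given $\theta=(\theta_v)$ with entries in $[-1,1]$, draw independent signs $U_v$ with means $\theta_v$. For each internal node set

$$
X_v=\begin{cases}U_v&\text{if $U$ is alive at $v$},\\0&\text{otherwise.}\end{cases}
$$

Let $\mathcal X$ be the range of the map $U\mapsto X$, and let $P_\theta$ be the law of $X$. For a path $w$, let $A_w$ be the event of being alive at $w$. The collection $\mathcal A$ consists of the events $A_w$ for *admissible* paths, meaning those with $\sum_{t\le T}b_t\ge T/50$.

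Along any node, $X$ determines the deviations up to and including the first exit from $[-h,h]$. Each $A_w$ is therefore a subset of $\mathcal X$.

Call $\theta$ *good* if $\sum_{t\le T}|\theta_{v_t}|\ge T/12$ along every path. Let $\pi_0$ be the prior under which the $\theta_v$ are independent and uniform on $[-1,1]$.

Under $\pi_0$, the sum along one path is a sum of $T$ independent uniform variables on $[0,1]$. It is below $T/12$ with probability at most $(T/12)^T/T!\le(e/12)^T$. There are $4^T$ paths, so

$$
\pi_0(\theta\text{ is good})\ge1-(e/3)^T\ge\tfrac12. \tag{3}
$$

We take $\mathcal P=\{P_\theta:\theta\text{ good}\}$, and we let $\pi$ be induced by $\pi_0$ conditioned on $\theta$ being good.

**Lemma 1 (Steering by queries).** A deterministic algorithm with $2T$ queries of additive tolerance $0.01$ finds, for every good $\theta$, an admissible path $w$ with $P_\theta(A_w)\ge0.999$.

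*Proof.* At step $t$ the algorithm is at the node $v_t$. It asks the queries

$$
q_t=\mathbb I[X_{v_t}=1],\qquad q'_t=\mathbb I[X_{v_t}\ne0\text{ and }D_{t-1}>0].
$$

It sets $a_t=1$ if the first answer is at least $1/2$, and $a_t=-1$ otherwise. It obtains $b_t$ from the second answer by the same rule.

Fix $\theta$ and any sequence of valid answers. This fixes a path $w$. Write

$$
\Delta_t=\mathbb E_\theta D_t=\sum_{s\le t}(a_s\theta_{v_s}-b_s).
$$

By (2), the event $E=\{|D_t-\Delta_t|<4\sigma\text{ for all }t\le T\}$ has probability at least $1-2e^{-8}>0.999$.

We show by induction that $|\Delta_t|\le4\sigma+2$. Suppose this holds up to time $t-1$. Since $8\sigma+2\le h$, the observation is alive at $v_t$ on $E$. There are three cases.

- If $\Delta_{t-1}\ge4\sigma$, then $q'_t=1$ on $E$. Hence $b_t=1$ and $\Delta_t\in[\Delta_{t-1}-2,\Delta_{t-1}]$.
- If $\Delta_{t-1}\le-4\sigma$, then $q'_t=0$ on $E$. Hence $b_t=-1$ and $\Delta_t\in[\Delta_{t-1},\Delta_{t-1}+2]$.
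- Otherwise, $|\Delta_t|\le|\Delta_{t-1}|+2\le4\sigma+2$.

This completes the induction. It also shows that $E$ implies $A_w$, so $P_\theta(A_w)\ge0.999$.

It remains to check admissibility. The observation is alive at $v_t$ with probability at least $0.999$, so $P_\theta(q_t)$ is within $0.001$ of $(1+\theta_{v_t})/2$. Because $1/64>0.011$, the weight $a_t$ equals the sign of $\theta_{v_t}$ whenever $|\theta_{v_t}|\ge1/32$. In all cases, therefore, $a_t\theta_{v_t}\ge|\theta_{v_t}|-1/16$. For good $\theta$,

$$
\sum_{t\le T}b_t=\sum_{t\le T}a_t\theta_{v_t}-\Delta_T\ge\frac T{48}-6\sigma\ge\frac T{50},
$$

where the last step uses $\sigma\ge7200$. ∎

Now let $X^1,\dots,X^n\in\mathcal X$ be observations. Let $n_v$ be the number of them that are alive at $v$, and define

$$
\mu_v=\frac{1}{n_v+2}\sum_{i=1}^nX^i_v .
$$

This definition gives, also when $n_v=0$,

$$
\sum_{i:\,X^i_v\ne0}\left(X^i_v-\mu_v\right)=2\mu_v. \tag{4}
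$$

**Lemma 2 (Posterior predictive distribution).** Let $\theta\sim\pi_0$ and draw the observations independently from $P_\theta$. Given the observations, the signs $U_v$ underlying a fresh draw are independent with means $\mu_v$.

*Proof.* Fix $x\in\mathcal X$. By induction on depth, $X=x$ if and only if $U_v=x_v$ at all nodes with $x_v\ne0$. Therefore

$$
P_\theta(\{x\})=\prod_{v:\,x_v\ne0}\frac{1+x_v\theta_v}{2}.
$$

Both the prior and the likelihood factor over nodes, so the $\theta_v$ are independent under the posterior. If $n_v^+$ and $n_v^-$ count the two observed signs at $v$, then $(1+\theta_v)/2$ has the $\mathrm{beta}(n_v^++1,n_v^-+1)$ posterior distribution. The posterior mean of $\theta_v$ is thus $(n_v^+-n_v^-)/(n_v+2)=\mu_v$. Integrating the product law of the fresh signs against this product posterior proves the claim. ∎

Along a path, define the predicted deviation and its maximum by

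$$
M_t=\sum_{s\le t}(a_s\mu_{v_s}-b_s),\qquad M^*=\max_{t\le T}|M_t|.
$$

**Lemma 3 (Every admissible band misses the prediction).** For every data set and every admissible path,

$$
M^*\ge\frac{T}{25(n+2)}-(h+2).
$$

*Proof.* Let $T_i$ be the largest $t\le T$ such that observation $i$ is alive at $v_t$. Then $X^i_{v_t}\ne0$ exactly when $t\le T_i$. Write $D^i$ for its deviation. We have $|D^i_{T_i-1}|\le h$, and hence $|D^i_{T_i}|\le h+2$. It follows that

$$
\sum_{i=1}^n\left(D^i_{T_i}-M_{T_i}\right)\le n(h+2+M^*).
$$

On the other hand, exchanging the order of summation and using (4) gives

$$
\begin{aligned}
\sum_{i=1}^n\left(D^i_{T_i}-M_{T_i}\right)
&=\sum_{t\le T}a_t\sum_{i:\,T_i\ge t}\left(X^i_{v_t}-\mu_{v_t}\right)
=2\sum_{t\le T}a_t\mu_{v_t}\\
&=2M_T+2\sum_{t\le T}b_t\;\ge\;\frac T{25}-2M^*.
\end{aligned}
$$

Thus $(n+2)M^*\ge T/25-n(h+2)$, which implies the claim. ∎

**Proof of Theorem 1.** Part 1 is Lemma 1.

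For part 2, first let $\theta\sim\pi_0$. Condition on the observations and on the estimator's independent randomness. This fixes an admissible path $w$ with $\hat A=A_w$, and Lemma 2 still describes a fresh draw. By Lemma 3 and $\sigma\ge1100(n+2)$,

$$
M^*-h\ge\frac{T}{25(n+2)}-22\sigma\ge\frac{T}{50(n+2)}.
$$

Choose $t$ with $|M_t|=M^*$. A fresh draw in $A_w$ has $|D_t|\le h$. Its deviation therefore differs from its conditional mean $M_t$ by at least $M^*-h$, in a direction fixed by the sign of $M_t$. Lemma 2 and (2) bound the conditional probability of this event by

$$
\exp\left(-\frac{(M^*-h)^2}{2T}\right)\le\exp\left(-\frac{T}{5000(n+2)^2}\right).
$$

The conditional probability that a fresh draw lies in $A_w$ equals the posterior expectation of $P_\theta(A_w)$. The same bound thus holds for $\mathbb E\,P_\theta(\hat A)$ under $\pi_0$. By (3), replacing $\pi_0$ with $\pi$ costs at most a factor of two. ∎

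### A.2. The exact rate

For distributions $R$ and $Q$, write $\|\sqrt R-\sqrt Q\|$ for the $L^2$ distance between the square roots of their densities.

**Lemma 4 (Hellinger chain rule).** Let $R$ and $Q$ be laws of $(Y_0,\dots,Y_k)$ with the same law of $Y_0$. Let $R_t$ and $Q_t$ be the conditional densities of $Y_t$ given the past, and put $\eta_t=\frac12\|\sqrt{R_t}-\sqrt{Q_t}\|^2$. Then

$$
\left\|\sqrt R-\sqrt Q\right\|^2\le34\,\mathbb E_R\sum_{t=1}^k\eta_t .
$$

*Proof.* Put $\ell_t=\sqrt{Q_t(Y_t)/R_t(Y_t)}$ and $L_t=\ell_1\cdots\ell_t$, with $L_0=1$. Under $R$ and given the past, $\ell_t$ has mean $1-\eta_t$ and second moment at most $1$. Hence $(\ell_t-1)^2$ has conditional mean at most $2\eta_t$.

Let $\varphi(x)=x$ on $[0,1]$ and $\varphi(x)=2-1/x$ for $x\ge1$. This function is continuously differentiable, with $0\le\varphi(x)\le\min\{x,2\}$ and $0\le x\varphi'(x)\le1$. For all $x,\ell\ge0$,

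$$
\varphi(x\ell)\ge\varphi(x)+x\varphi'(x)(\ell-1)-8(\ell-1)^2 .
$$

For $\ell\ge1/2$, this follows from Taylor's theorem, since the second derivative of $\ell\mapsto\varphi(x\ell)$ is almost everywhere at least $-2/\ell^2\ge-8$ on that range. For $\ell<1/2$, the right side is at most zero.

Taking expectations gives $\mathbb E_R\varphi(L_t)\ge\mathbb E_R\varphi(L_{t-1})-17\,\mathbb E_R\eta_t$. Consequently,

$$
\tfrac12\left\|\sqrt R-\sqrt Q\right\|^2=1-\mathbb E_RL_k\le1-\mathbb E_R\varphi(L_k)\le17\,\mathbb E_R\sum_t\eta_t .\qquad∎
$$

**Proof of Theorem 2.** *Lower bound.* Take $T=\lfloor k/2\rfloor$ and $\rho=300^2/m$. Add a symbol $\bot$ to the space in Theorem 1, and replace each $P$ by the distribution $P^\rho$ that draws from $P$ with probability $\rho$ and otherwise returns $\bot$. An event in $\mathcal A$ is acceptable if its probability is at least half of the maximum over $\mathcal A$.

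Extend each query by $q(\bot)=0$. An $m$-accurate answer $\hat p$ for $P^\rho$ satisfies

$$
\left|\sqrt{\hat p/\rho}-\sqrt{P(q)}\right|\le\frac1{300},
$$

so $|\hat p/\rho-P(q)|<0.01$. By part 1 of Theorem 1, the problem is $(k,m)$-solvable, and every acceptable $A$ has $P(A)>0.49$.

Suppose that $10n\rho+2\le\sqrt T/1100$. The positions of the symbol $\bot$ among $n$ draws are independent of $P$. By Markov's inequality, with probability at least $0.9$ there are at most $10n\rho$ other draws. Conditional on such positions, part 2 of Theorem 1 gives $\mathbb E\,P(\hat A)\le2e^{-242}$.

The success probability under the prior is therefore at most $0.1+2e^{-242}/0.49<2/3$. Hence the sample complexity exceeds

$$
\frac{\sqrt T/1100-2}{10\rho}\ge\frac{m\sqrt T}{22000\cdot300^2}.
$$

*Upper bound.* Let $\delta=m^{-1/2}$ and $S(q)=\frac1n\sum_iq(X^i)$. Define

$$
\psi(z)=\sqrt{2/\delta}\,\cos(\pi z/\delta)\,\mathbb I[|z|\le\delta/2],
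$$

where $\pi$ now denotes the usual constant. Then $\|\psi\|=1$ and $\|\psi'\|=\pi/\delta$. Translating $\psi$ by $u$ thus moves it by at most $\pi|u|/\delta$ in $L^2$.

Run the query algorithm. For its query $q_t$, draw independent noise $\xi_t$ with density $\psi^2$, set

$$
Y_t=\sqrt{S(q_t)}+\xi_t,
$$

and answer $\max\{Y_t,0\}^2$. All answers are $m$-accurate outside the event

$$
F=\left\{\left|Y_t-\sqrt{P(q_t)}\right|>\delta\text{ for some }t\right\}.
$$

Let $I$ be an independent uniform index in $\{1,\dots,n\}$. Let $R$ be the joint law of $I$, the sample, and $Y=(Y_1,\dots,Y_k)$. Let $Q$ be the corresponding law when $S(q)$ is replaced throughout by $S^{-I}(q)=S(q)-q(X^I)/n$. Under $Q$, the observation $X^I$ has law $P$ and is independent of $Y$.

For any query with $S(q)>0$,

$$
\frac1n\sum_i\left(\sqrt{S(q)}-\sqrt{S^{-i}(q)}\right)^2\le\frac1n\sum_i\frac{q(X^i)^2}{n^2S(q)}\le\frac1{n^2}.
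$$

The left side vanishes if $S(q)=0$. Apply Lemma 4 with $Y_0$ consisting of $I$ and the sample. Under $R$, the index $I$ is independent of the sample and of $Y$, so $\mathbb E_R\eta_t\le\pi^2/(2\delta^2n^2)$. Since $\sqrt{17}\,\pi<13$, we obtain

$$
\left\|\sqrt R-\sqrt Q\right\|\le\frac{13\sqrt k}{\delta n}. \tag{5}
$$

We next construct a statistic that separates $R$ from $Q$ if $F$ is likely. On $F$, let $t$ be the first offending index. Put $q=q_t$ and $p=P(q)$, and let $s$ be the sign of $Y_t-\sqrt p$. For fixed $P$, these are functions of $Y$. Define

$$
g=\frac{s\,(q(X^I)-p)}{\nu},\qquad \nu=\sqrt p+|Y_t|+\delta/2,
$$

and put $g=0$ outside $F$. The variance of $q$ under $P$ is at most $p$, so $\mathbb E_Qg=0$ and $\mathbb E_Qg^2\le1$.

Under $R$, we have $|Y_t-\sqrt{S(q)}|\le\delta/2$. On $F$, this implies

$$
s\left(\sqrt{S(q)}-\sqrt p\right)\ge\frac\delta2,\qquad
\sqrt{S(q)}+\sqrt p\le\nu\le3\left(\sqrt{S(q)}+\sqrt p\right).
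$$

On $F$, the average of $g$ over $I$ is therefore $s(S(q)-p)/\nu\ge\delta/6$. The average of $g^2$ is at most $(S(q)+p)/\nu^2\le1$. By the Cauchy–Schwarz inequality and (5),

$$
\frac\delta6R(F)\le\mathbb E_Rg-\mathbb E_Qg
\le\left\|\sqrt R-\sqrt Q\right\|\left(\sqrt{\mathbb E_Rg^2}+\sqrt{\mathbb E_Qg^2}\right)
\le\frac{26\sqrt k}{\delta n}.
$$

Hence $R(F)\le156\,m\sqrt k/n$, which is at most $1/3$ for $n=\lceil468\,m\sqrt k\rceil$. ∎

### A.3. Identification

Assume the hypotheses of Theorem 3. Put $\delta=m^{-1/2}$, $J=\lfloor\sqrt m\rfloor+1$, and $\Lambda=\log(10kJ)$.

The cells $[j\delta,(j+1)\delta)$ for $0\le j<J$ cover $[0,1]$. If $\sqrt{P(q)}$ lies in cell $j$, then $(j\delta)^2$ is an $m$-accurate answer. The algorithm identifies $P$ from $k$ such answers, so $|\mathcal P|\le J^k$. Below, $H$ denotes entropy and $I(\cdot\,;\cdot)$ denotes mutual information.

**Lemma 5 (Information in one observation).** Let $P$ have any prior on $\mathcal P$, and let $X$ be one draw from $P$. Then

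$$
H(P)\le m\Lambda\,I(P;X)+0.1 .
$$

*Proof.* We run the algorithm and record symbols $Z_1,\dots,Z_k$, each a function of $P$. At step $t$, put $\bar p_t=\mathbb E[P(q_t)\mid Z_{<t}]$. If $\bar p_t$ is $m$-accurate for $P$, answer $\bar p_t$ and set $Z_t=*$. Otherwise, let $Z_t=j$ be the cell containing $\sqrt{P(q_t)}$ and answer $(j\delta)^2$.

All answers are $m$-accurate and determined by the symbols, so $Z=(Z_1,\dots,Z_k)$ determines $P$. With $d_t=\Pr(Z_t\ne*)$,

$$
H(P)\le\sum_tH(Z_t)\le\sum_td_t\log\frac{eJ}{d_t}\le\Lambda\sum_td_t+0.1 .
$$

The last step uses $d\log(e\varepsilon/d)\le\varepsilon$ with $\varepsilon=1/(10k)$.

Now fix $Z_{\le t}$ with $Z_t\ne*$. The possible values of $\sqrt{P(q_t)}$ lie in one cell of length $\delta$, and each is farther than $\delta$ from $\sqrt{\bar p_t}$. They are therefore all on the same side of $\sqrt{\bar p_t}$. It follows that $p_t=\mathbb E[P(q_t)\mid Z_{\le t}]$ satisfies $|\sqrt{p_t}-\sqrt{\bar p_t}|\ge\delta$.

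Apply data processing to a coin with success probability $q_t(X)$, and use $\mathrm{KL}(R\,\|\,Q)\ge\|\sqrt R-\sqrt Q\|^2$. This gives

$$
I(Z_t;X\mid Z_{<t})\ge\mathbb E\,\mathrm{KL}\big(\mathrm{Bernoulli}(p_t)\,\|\,\mathrm{Bernoulli}(\bar p_t)\big)\ge\frac{d_t}{m}.
$$

By the chain rule, $\sum_td_t\le m\,I(Z;X)=m\,I(P;X)$, which proves the lemma. ∎

**Proof of Theorem 3.** Fix a prior and let $H_j=H(P\mid X^1,\dots,X^j)$. Apply Lemma 5 to the posterior after $j$ observations, and average over those observations:

$$
H_j-0.1\le m\Lambda\,(H_j-H_{j+1}).
$$

Equivalently, $H_{j+1}-0.1\le\left(1-\frac1{m\Lambda}\right)(H_j-0.1)$. Since $H_0\le k\log J$, for $n=\lceil m\Lambda^2\rceil$ we obtain

$$
H_n\le0.1+e^{-\Lambda}k\log J\le0.2 .
$$

A distribution whose largest mass is $u$ has entropy at least $-\log u\ge1-u$. The posterior mode therefore has error probability at most $0.2$.

This holds for every prior. Because $\mathcal P$ and $\mathcal X$ are finite, the minimax theorem gives one randomized estimator with error probability at most $0.2$ for every $P\in\mathcal P$. Finally, $J\le2\sqrt m$ gives $\Lambda\le\log(20k\sqrt m)$. ∎
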